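# A sharp volume bound from the Jones polynomial for all semi-adequate links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic $A$-adequate link $K$ satisfies $\operatorname{vol}(S^3\setminus K)\ge v_8(|\beta'_K|-1)$, where $\beta'_K$ is the penultimate coefficient of the Jones polynomial. The inequality is sharp. It was previously known only under extra diagrammatic hypotheses, or with a correction term counting essential product disks.

## 1. Introduction

A Kauffman state $\sigma$ of a link diagram has a state graph $\mathbb G_\sigma$, with a vertex for each state circle and an edge for each crossing. Identifying parallel edges gives the reduced graph $\mathbb G'_\sigma$. The state is *adequate* if $\mathbb G_\sigma$ has no loops. It is *homogeneous* if, in each complementary region of the circles, all crossings are resolved in the same way.

If the all-$A$ state is adequate, the penultimate Jones coefficient satisfies $|\beta'_K|=b_1(\mathbb G'_A)$. Likewise, if the all-$B$ state is adequate, the second coefficient satisfies $|\beta_K|=b_1(\mathbb G'_B)$ [DL1]. Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron.

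**Previous results.** For alternating links, these coefficients bound the volume from below [La, DL2, AST]. The same holds for highly twisted adequate links [FKP1]. The best general result is due to Futer, Kalfagianni and Purcell [FKP2, Theorem 9.3]: for a prime $A$-adequate diagram of a hyperbolic link,
$$\operatorname{vol}(S^3\setminus K)\ \ge\ v_8\big(|\beta'_K|-1-\|E_c\|\big).$$
Here $\|E_c\|$ counts complex essential product disks. It vanishes when every 2-edge loop lies in a twist region, and for most Montesinos links [FKP2]. Finlinson and Purcell [FP] proved $\|E_c\|\le1$ for the remaining Montesinos links. Further special cases appear in [Gi, BMPW].

Removing the correction term is one of the problems raised in [FKP2, Chapter 10]. To my knowledge, no lower bound linear in $|\beta'_K|$ was known for all adequate links, or even for all positive links.

**Theorem 1.** *Let $K$ be a hyperbolic link with a diagram having an adequate homogeneous state $\sigma$, and let $n=b_1(\mathbb G'_\sigma)\ge 2$. Then the exterior $M$ of $K$ contains an essential surface $\Sigma$ with $-\chi(\operatorname{guts}(M\backslash\!\backslash\Sigma))\ge n-1$. Consequently $\operatorname{vol}(M)\ge v_8(n-1)$.*

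**Corollary 2.** *Every hyperbolic $A$-adequate link satisfies*
$$\operatorname{vol}(S^3\setminus K)\ge v_8(|\beta'_K|-1).$$
*Every hyperbolic adequate link satisfies $\operatorname{vol}(S^3\setminus K)\ge \frac{v_8}{2}(|\beta_K|+|\beta'_K|-2)$.*

Equality holds for the Borromean rings. The constant $v_8$ is also asymptotically optimal. The pretzel link $P(2,\dots,2)$ with $r$ columns has $n=r-1$ and volume less than $rv_8$, since it is a Dehn filling of a belted sum of $r$ Whitehead links.

We make no claim about upper bounds, or about the existence of a diagram with $\|E_c\|=0$. Our surface need not be a state surface.

**Method.** As in [FP], we bound volume by limiting the product part of the complement of a surface. Instead of counting product disks, we move the surface until the surplus ones disappear.

In §3 we replace the guts of a surface by $I$-bundles, obtaining a manifold with a fibred double cover. In §4 we pass to a vertex of a polyhedron defined by the Thurston norm. In §5 we slide components of the guts until they merge.

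The relation between guts and faces of the norm ball goes back to Agol [Ag]. Moving a taut surface across a component of its guts appears in Agol–Zhang [AZ]. Our starting surface is a Neuwirth-type surface, as in [OR].

## 2. Background

Surfaces are compact and properly embedded, and may be disconnected. Surfaces denoted $\Sigma$ or $F$ are two-sided. Subsurfaces are $\pi_1$-injective and have no disk components. The copies of $\Sigma$ in the cut manifold $N\backslash\!\backslash\Sigma$ form its *horizontal boundary*. For $\pi_1$-injective $\Sigma$, its lifts to the universal cover are called *planes*. They are the edges of the dual tree.

We use four standard results.

**(A)** [JS, Jo] Let $N$ be irreducible. The *window* of $N\backslash\!\backslash\Sigma$ is the union of the $I$-bundle components with $\chi<0$ of its characteristic submanifold, taken relative to the horizontal boundary.

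- Fibres of the window join distinct planes.
- Any $I$-bundle whose components have $\chi<0$, and whose ends form a subsurface of the horizontal boundary, is isotopic to a sub-bundle of the window.
- A non-abelian subgroup preserves at most two planes at a vertex of the dual tree. If it preserves two, it preserves a lift of a window component joining them.

**(B)** [AST, Theorem 9.1] If $\Sigma$ is essential in a finite-volume hyperbolic manifold $M$, then $\operatorname{vol}(M)\ge -v_8\chi(\operatorname{guts})$, where $\chi(\operatorname{guts})=\chi(M\backslash\!\backslash\Sigma)-\chi(\text{window})$.

**(C)** Such an $M$ contains finitely many isotopy classes of essential surfaces of given Euler characteristic (see [LT]). If $M\backslash\!\backslash\Sigma$ is not an $I$-bundle, then $\Sigma$ is geometrically finite [Bo], so a loxodromic element preserves only finitely many planes.

**(D)** [Th] The Thurston norm, relative to any subsurface of the boundary, is the maximum of finitely many integral linear forms. A fibration whose fibre has $\chi<0$ determines a linear form $\ell$, bounded above by the norm. The classes with norm equal to $\ell$ form a cone containing the fibre class in its interior. All integral interior classes are fibred. A norm-minimizing surface in such a class, without spheres or disks, consists of fibres and null-homologous annuli and tori.

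Now let $W$ be a compact irreducible 3-manifold whose boundary is divided into *vertical* annuli and a *horizontal* part, both $\pi_1$-injective. Call $W$ **reduced** if:

1. no spanning arc of a vertical annulus is homotopic rel endpoints into the horizontal boundary;
2. $W$ has empty window;
3. no component of $W$, with this division of its boundary, is an $I$-bundle.

The universal cover of a reduced solid torus has at least three horizontal strips, called *prongs*.

**Lemma 3.** *Suppose $\Sigma\subset M$ meets every boundary torus, and $M\backslash\!\backslash\Sigma=W\cup J$, glued along the vertical annuli of $W$. Suppose $W$ is reduced, and $J$ is an $I$-bundle that contains the annuli of $\partial M$ and has no component with $\chi>0$.*

*Then $\Sigma$ is essential, its components have $\chi<0$, and fibres of $J$ join distinct planes. The window consists of the components of $J$ with $\chi<0$. In particular $\chi(\operatorname{guts})=\chi(W)$.*

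*Proof.* The universal cover of a component of $M\backslash\!\backslash\Sigma$ is a tree of lifts of pieces, glued along strips. By (1), the horizontal boundary components of the pieces are also glued in a tree pattern, and the two sides of a strip lie in different planes. So $\Sigma$ is incompressible and boundary-incompressible. Since $M$ is hyperbolic and $\Sigma$ meets every cusp, its components have $\chi<0$.

No lift of $W$ has two strips joining the same two planes. Indeed, the stabilizers of two such strips would generate a non-abelian group, contradicting (2), unless the component were a solid torus with two prongs, contradicting (3).

Let a non-abelian group preserve two boundary planes. The pieces meeting both form an invariant subtree, which is non-empty because strips have cyclic stabilizers. By (2) it is not a single lift of $W$. By the previous paragraph it contains exactly one lift of a component of $J$. That lift is therefore invariant. ∎

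## 3. A semi-fibred model

Let $\Gamma$ be a connected plane graph without loops. Let $S_\Gamma$ be the checkerboard surface with a disk for each vertex and a half-twisted band for each edge, all twists having the same sign. Its normal $I$-bundle $N(S_\Gamma)$ is a regular neighbourhood of $\Gamma$. Let $E_\Gamma$ be the complementary handlebody, with the inherited horizontal and vertical boundary.

Call $\Gamma$ *basic* if it is simple and 2-connected, with at least three vertices. Then $E_\Gamma$ is reduced:

- The surface $S_\Gamma$ is essential [FKP2, Theorem 3.19], which gives (1).
- A prime $A$-adequate diagram without 2-edge loops has $\chi_-(\operatorname{guts})=\chi_-(\mathbb G_A)$ [FKP3, Theorem 3.5 and Proposition 3.9]. Since $\chi(E_\Gamma)=\chi(\Gamma)$, this gives (2).
- Condition (3) follows unless $\Gamma$ is a cycle, of length $m\ge3$. Then $E_\Gamma$ is a solid torus with $m$ prongs. Its annuli wind $p$ times, where $p=m/2$ for even $m$ and $p=m$ for odd $m$.

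**Lemma 4.** *There is a separating surface $F\subset M$ meeting each boundary torus in two longitudes, with $M\backslash\!\backslash F=G\cup J$ as in Lemma 3. Here $G=\bigsqcup_j E_{\Gamma_j}$, the graphs $\Gamma_j$ are basic, and $\sum_j b_1(\Gamma_j)=n$. The components of $G$ lie in disjoint balls in $S^3$, and each is isotopic to its standard embedding.*

*Proof.* Take disjoint spheres meeting the projection sphere in the state circles. Thicken the half-twisted band at each crossing to a solid tube, and tube the spheres together along these tubes. The result is a closed surface containing $K$. Let $F$ be its intersection with $M$.

Each complementary region $r$ of the state circles gives a connected plane graph $\Gamma_r$, whose vertices are its boundary circles and whose edges are its crossings. The corresponding chamber between the spheres, minus its tubes, is $E_{\Gamma_r}$. Each solid tube is a product $\text{band}\times I$, attached at its ends to the vertical boundaries of the neighbouring chambers.

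So $M\backslash\!\backslash F$ is the union of the $E_{\Gamma_r}$ and an $I$-bundle. The graphs $\Gamma_r$ are glued along vertices in a tree pattern to form $\mathbb G_\sigma$, so $\sum_r b_1(\Gamma'_r)=n$.

We split these graphs further. Suppose $\Gamma$ has parallel edges $e,e'$. A sphere through the loop $e\cup e'$ meets $E_\Gamma$ in two product disks, one above and one below the plane. On either side, their core arcs close up the tangle with a single crossing of the same sign. So the disks cut $E_\Gamma$ into standardly embedded copies of $E_{\Gamma_1}$ and $E_{\Gamma_2}$, where $\Gamma_i$ is the part of $\Gamma$ on one side, with $e$ and $e'$ identified.

At a cut vertex, a sphere meeting $E_\Gamma$ in one product disk splits it similarly. Both operations preserve the sum of the first Betti numbers of the reduced graphs.

We end with basic graphs, single edges and single vertices. For the last two, $E_\Gamma$ is an $I$-bundle. Put these into $J$, together with collars of all vertical annuli. Every component of $J$ then contains an annulus of $\partial M$, so none has $\chi>0$. ∎

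Replace each $E_{\Gamma_j}$ by a copy of $N(S_{\Gamma_j})$, glued by the identity of their common boundary. Let $G^\circ$ be the union of these copies. This changes $M$ into a manifold $X$. It changes $S^3$ into a connected sum of doubled handlebodies,
$$\widehat X=\#^n\,S^1\times S^2 .$$
So $\widehat X$ is the meridional filling of $X$, and $\mathbb F=\pi_1\widehat X$ is free of rank $n$.

By construction, $X\backslash\!\backslash F$ is an $I$-bundle. Let $B$ be its zero section, so that $X\backslash\!\backslash B=F\times I$. Let $R=\bigsqcup S_{\Gamma_j}\subset B$ be the zero section of $G^\circ$.

Let $Y$ be the common exterior of $G\subset M$ and $G^\circ\subset X$. We shrink $G$ and $G^\circ$ by collars when convenient, so a surface disjoint from $R$ may be regarded as lying in $Y$. A submanifold with frontier in $Y$ has a version in $M$ and a version in $X$, with equal Euler characteristics. We use the same letter for both. The word "reduced" always refers to $M$.

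The $I$-fibres define a line field on $X$. Let $w$ be its orientation character. It is trivial on boundary tori, so it factors through $\mathbb F$. Let $\widetilde X$ be the associated double cover, with deck involution $\tau$. Tildes denote preimages in $\widetilde X$. If $w$ is trivial, $\widetilde X$ consists of two copies of $X$, and we argue componentwise.

The manifold $\widetilde X$ fibres over the circle, and $\widetilde F$ and $\widetilde B$ are unions of fibres. Let $\phi_0=[\widetilde F]\in H^1(\widetilde X)$, and let $\ell$ be as in (D). Orient the meridians of $\widetilde X$ so that $\phi_0$ is positive on them.

**Observation.** An isotopy of a surface that removes a trivial circle of intersection with $B$, or an innermost boundary-parallel annulus in $X\backslash\!\backslash B$, only deletes curves from the intersection with $B$. So if the surface was disjoint from $R$, the new surface is too. The same holds in $\widetilde X$.

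**Lemma 5.** *No essential torus or annulus of $\widetilde X$ is disjoint from $\widetilde R$. Hence every torus in $\widetilde Y$ bounds, in $\widetilde X$, a solid torus, a boundary collar, or a submanifold of a ball.*

*Proof.* By the Observation, such a torus can be made a union of vertical annuli missing $\widetilde R$. Map it to $Y\subset M$. Its intersection curve $c$ with a fibre is non-trivial in $M$ and fixes an edge of the tree dual to $F$. A transverse loop acts hyperbolically on this tree, by Lemma 3. So the torus injects in $\pi_1M$ and is peripheral there. The planes along its axis then meet the corresponding cusp, so $c$ is peripheral in $F$. The torus is therefore boundary-parallel in $\widetilde X$.

An annulus on whose core $\phi_0$ vanishes lifts to $\text{fibre}\times\mathbb R$, and is inessential. Any other essential annulus meets $\widetilde F$ in an essential arc. If it missed $\widetilde R$, it would map to an essential singular annulus in $M$, which is impossible. ∎

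The next lemma is the source of the number $n-1$.

**Lemma 6.** *Let $Z\subset\widehat X$ be a compact submanifold. Suppose it contains a surface of $X$ whose preimage is dual to a class $\phi\in H^1(\widetilde X)$ that agrees on meridians with a non-zero multiple of $\phi_0$. Let $H_i\le\mathbb F$ be the images of the fundamental groups of the components of $Z$. Then*
$$\sum_i\max(\operatorname{rank}H_i-1,0)\ge n-1.$$

*Proof.* By M. Hall's theorem, there is a normal subgroup $\mathbb F_1\le\ker w$ of finite index $d$ in $\mathbb F$ such that, for each non-trivial $H_i$, the group $H_i\cap \mathbb F_1$ has non-zero image in $A=H_1(\mathbb F_1;\mathbb Z)$. Let $X_1\to X$ be the corresponding cover. Use twisted coefficients in the fraction field $\mathbb K$ of $\mathbb Q[A]$.

We have $\dim H^1(\mathbb F_1;\mathbb K)=d(n-1)$. The restriction map to the preimage of $Z$ factors through the cohomology of $d$-fold covers of graphs with fundamental groups $H_i$. These covers have $H^0=0$ when $H_i\neq 1$. So the restriction has rank at most $d\sum\max(\operatorname{rank}H_i-1,0)$. It suffices to show that it is injective.

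Rescale $\phi$ and $\phi_0$ to integral classes that agree on meridians. On $X_1$ their difference comes from a homomorphism $y\colon A\to\mathbb Z$. The Wang sequence shows that $X_1$ is acyclic with coefficients $\mathbb K(t)$ twisted by $t^{\phi_0}$. The field automorphism $a\mapsto at^{y(a)}$ shows that the same holds for $t^\phi$.

Suppose $u\in H^1(\mathbb F_1;\mathbb K)$ vanishes on the preimage of $Z$. On $X_1$, represent $u$ by a cocycle vanishing on a neighbourhood of the lifted surface, and $\phi$ by a cocycle supported in a smaller neighbourhood. Then $u$ is also a cocycle for the $t^\phi$-twisted coboundary $\delta_t$. So $u=\delta_tf$ for a 0-cochain $f$ over $\mathbb K(t)$.

If $f$ had a pole at $t=1$, its leading coefficient would be a non-zero element of $H^0(X_1;\mathbb K)=0$. So we may set $t=1$, and $u$ vanishes on $X_1$. Since $\pi_1X_1\to\mathbb F_1$ is onto, $u=0$. ∎

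## 4. An extremal surface

Call a surface $\Sigma\subset Y$ with boundary in $\partial X$ **taut** if $\widetilde\Sigma$ has a co-orientation, reversed by $\tau$, such that:

- all components have $\chi<0$, and $-\chi(\widetilde\Sigma)=\ell[\widetilde\Sigma]$;
- $\widetilde\Sigma$ meets every torus of $\partial\widetilde X$, and each boundary curve crosses the meridian positively.

A taut surface is norm-minimizing in $\widetilde X$, hence $\pi_1$-injective in $X$ and in $Y$.

Let $J(\Sigma)\subset Y\backslash\!\backslash\Sigma$ be the union of the window, collars of the annuli in $\partial X$, and all remaining components that are $I$-bundles in $Y$. Its components either have $\chi<0$ or are such collars. Let $W(\Sigma)\supset G$ be its complement in $M\backslash\!\backslash\Sigma$. Call $\Sigma$ **faithful** if $W(\Sigma)$ is reduced.

In $\widetilde X$, every fibre of $J(\Sigma)$ joins the positive side of $\widetilde\Sigma$ to the negative side. For the collars this is the boundary condition. If it failed on a window component, we could delete that component's horizontal boundary from $\widetilde\Sigma$ and insert its vertical boundary. This would give a homologous surface with no spheres or disks and smaller $-\chi$.

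Suppose $\Sigma$ is taut and $\pi_1$-injective in $M$. Let $H$ be a non-abelian subgroup of the stabilizer of a plane over $Y$. The $H$-invariant planes over $Y$ map injectively to those over $M$, because by (A) the map of fixed subtrees is locally injective. Say that $\Sigma$ has the *lifting property* if this map is always onto.

**Lemma 7.**

*(a) A taut surface as in Lemma 3 with $J\subset Y$ has the lifting property.*

*(b) The lifting property passes to unions of components.*

*(c) It implies conditions (1) and (2) for $W(\Sigma)$.*

*Proof.* In (a), consecutive invariant planes are joined through the window, which lies in $Y$. Part (b) is immediate. In (c), condition (1) follows from (A) and boundary-incompressibility. A window in $W(\Sigma)$ would give a non-abelian group, carried by the horizontal boundary of $W(\Sigma)$, preserving two adjacent planes over $M$. It would then preserve two over $Y$, and so be carried by $J(\Sigma)$ on the same side. This is impossible. ∎

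### The vertex

The classes in $H_2(\widetilde Y,\partial\widetilde X;\mathbb R)$ whose Thurston norm equals $\ell$ form a rational polyhedral cone. Let $\mathcal C\subset H^1(\widetilde X;\mathbb R)$ be its image.

This cone contains no line. Indeed, if $\pm\psi\in\mathcal C$ with $\psi$ rational, then $\ell(\psi)=0$. So a multiple of $\psi$ is represented in $\widetilde Y$ by a surface of norm zero, and $\psi=0$ by Lemma 5. Therefore
$$\mathcal P=\{\psi\in\mathcal C:\ \tau^*\psi=-\psi,\ \ \psi=\phi_0\text{ on meridians}\}$$
has a rational vertex $\phi$, which we fix. A *vertex surface* is a taut surface whose class is a positive multiple of $\phi$.

If $w$ is trivial then $\mathcal P=\{\phi_0\}$, because $R$ and the meridians generate $H_1(X)$.

**Lemma 8.** *For every vertex surface $\Sigma$, the restriction $H^1(\widehat X;\mathbb Q^w)\to H^1(W(\Sigma);\mathbb Q^w)$ is injective.*

*Proof.* Let $W^-$ be a slightly shrunken copy of $\widetilde W(\Sigma)$. The oriented fibres of $J(\Sigma)$ extend to a vector field $v$ on $\widetilde X\setminus W^-$, tangent to $\partial\widetilde X$. There is a closed 1-form $\omega$ dual to $\widetilde\Sigma$ that vanishes on $W^-$ and has $\omega(v)>0$ elsewhere.

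A class in the kernel gives an anti-invariant class $\xi\in H^1(\widetilde X;\mathbb Q)$ vanishing on meridians. Represent it by a closed form $\eta$ compactly supported off $W^-$, with rational relative periods.

For small rational $\epsilon$, the forms $\omega\pm\epsilon\eta$ are positive on $v$. After multiplication by an integer $q$, they define maps to the circle that send $W^-$ to a point and are submersions elsewhere.

Take regular level sets $S_\pm\subset\widetilde Y$. They contain no disks, since their boundary curves are essential. They contain no spheres, since a ball bounded by one would miss $W^-$ and contain a critical point.

Both surfaces are transverse to $v$, so their Euler characteristics are computed by the relative Euler class of $v^\perp$. Thus
$$-\chi(S_+)-\chi(S_-)=-2q\chi(\widetilde\Sigma)=\ell[S_+]+\ell[S_-].$$
By (D), $-\chi(S_\pm)=\ell[S_\pm]$. So $[\widetilde\Sigma]\pm\epsilon\xi\in\mathcal C$. Since $\phi$ is a vertex, $\xi=0$. ∎

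Call $\Sigma$ *separating* if its complement can be coloured black and white, with the colour changing across $\Sigma$.

**Proposition 9.** *There is a faithful separating vertex surface.*

*Proof.* **Step 1: a vertex surface.** Choose a surface $S\subset\widetilde Y$ representing a multiple of $\phi$, with $\chi_-(S)=\ell[S]$ and coherently oriented boundary. By Lemma 5 we may discard its components with $\chi\ge0$.

Give $\tau S$ the reversed co-orientation. Make the boundaries of $S$ and $\tau S$ disjoint, and remove trivial intersection circles by the usual equivariant innermost disk exchange. The oriented sum is $\tau$-invariant and has $-\chi=\ell$. Discard its tori and project it to $Y$. The frontier of a regular neighbourhood of the image is a separating vertex surface $\Sigma$.

Put $\partial\Sigma$ in minimal position with $\partial B$. By the Observation, we may assume that $\Sigma\cap B$ has no trivial circles and that $\Sigma\backslash\!\backslash B$ has no boundary-parallel annuli bounded by circles of $\Sigma\cap B$. One-sidedness of $B$ causes no difficulty: the two ends of such an annulus are distinct curves of $B$, since $\Sigma$ has no torus components.

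**Step 2: nearby surfaces.** Take a thin neighbourhood $N(B)$, met vertically by $\Sigma$, with $G^\circ=N(B)|_R$. Let $\Sigma_k$ be the oriented sum of the frontier of $N(B)$ with $k$ parallel copies of $\Sigma$. It contains the horizontal boundary of $G^\circ$.

The surface $\widetilde\Sigma_k$ has no spheres or disks, satisfies $-\chi=\ell$, and represents an interior class of the fibred cone. Its components with boundary are positive on meridians. By (D), it consists of fibres and possibly tori.

Suppose it contains a torus $T$. Being disjoint from a fibre, $T$ is compressible. It also contains an essential curve in a level parallel to $\widetilde F$. Hence $\phi_0$ vanishes on $T$, and $T$ lifts to the infinite cyclic cover for $\phi_0$, where it bounds a compact region.

At either the highest or the lowest point of this lift, the co-orientation points downward. All level pieces point upward. So this point lies in an annulus coming from $\Sigma$ with both ends on the same level. That annulus is boundary-parallel, contrary to Step 1.

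Thus $X\backslash\!\backslash\Sigma_k$ is an $I$-bundle. The vertical annuli of $G^\circ$ join its opposite sides in $\widetilde X$, so they can be made vertical in it. Therefore $M\backslash\!\backslash\Sigma_k$ is the union of $G$ and an $I$-bundle in $Y$. By Lemmas 3 and 7, $\Sigma_k$ is essential in $M$ and has the lifting property.

**Step 3: passing to $\Sigma$.** Within a collar of $\Sigma$, crossing a curve or arc of the oriented sum shifts the sheet of $\Sigma_k$ by $\pm1$. This gives:

(∗) Suppose a finite graph maps to $\Sigma$, and each of its loops has zero algebraic intersection with $F$. Then for large $k$ the map can be pushed along the collar into $\Sigma_k$.

If a component of $\Sigma$ were not $\pi_1$-injective in $M$, the kernel would contain a non-trivial commutator. By (∗) it would push into $\Sigma_k$. It would be trivial there, and hence in $Y$, a contradiction.

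To prove the lifting property, let a non-abelian group $H$ stabilize a plane over $Y$, and let $\bar\Pi$ be an $H$-invariant plane over $M$. Take a finitely generated non-abelian $H_0\le[H,H]$.

By (∗), for large $k$ there are $H_0$-invariant planes of $\Sigma_k$ running beside both planes, along $H_0$-invariant graphs. Apply the lifting property of $\Sigma_k$, and push back along the collar, which lies in $Y$. This gives an $H_0$-invariant plane $\Pi$ over $Y$ mapping to $\bar\Pi$.

Such a plane is unique, so it is independent of $H_0$. It is thus the unique $[H,H]$-invariant plane mapping to $\bar\Pi$. By normality it is $H$-invariant.

**Step 4: condition (3).** By Lemma 7, it remains to exclude a component $U$ of $W(\Sigma)$ that is an $I$-bundle in $M$. Such a $U$ is a solid torus, by (2). By the definition of $J(\Sigma)$, it contains some $E_{\Gamma_j}$, which must also be a solid torus. Let $\gamma$ be the core of $E_{\Gamma_j}$, and $p\ge2$ the winding number of its annuli.

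If $p\nmid a$, then $\gamma^a$ permutes the prongs of $E_{\Gamma_j}$ freely. It therefore preserves exactly one piece in the decomposition of the universal cover of $M$ given by $\Sigma_k$. So $\gamma^a$ is not homotopic into $\Sigma_k$, and $\gamma$ is primitive in $\pi_1M$. Hence the core $c$ of a horizontal annulus of $U$ represents $\gamma$ if $U$ is a product, and $\gamma^2$ if $U$ is twisted.

By Lemma 5, the $X$-version of $U$ is a solid torus. Its group is generated by the core of $S_{\Gamma_j}\subset B$, since that core is a basis element of $\mathbb F$. So $c$ has zero algebraic intersection with $F$, and pushes into $\Sigma_k$ by (∗).

It follows that $U$ is twisted and $p=2$. Then $S_{\Gamma_j}$ is an annulus, so $w$ is trivial on $U$. But a lift of $U$ then has connected horizontal boundary, although its vertical annulus joins opposite sides of $\widetilde\Sigma$. This is a contradiction. ∎

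## 5. Merging components

Let $\mathcal S$ be the set of faithful separating vertex surfaces. If $w$ is trivial, require also that every component of $W(\Sigma)$ contain a component of $G$. In that case $F\in\mathcal S$.

Choose $\Sigma_0\in\mathcal S$ minimizing the number of components of $\widetilde W(\Sigma_0)$, and put $W_0=W(\Sigma_0)$.

**Proposition 10.** *If $w$ is trivial, then $W_0$ is connected. If $w$ is non-trivial, then it is non-trivial on every component of $W_0$.*

Suppose not. Choose a component $V$ of $W_0$ on which $w$ is trivial, and fix a lift of $V$ to $\widetilde X$.

Call $\Sigma\in\mathcal S$ *adapted* if its complement is the union of an $I$-bundle in $Y$ and an isotopic copy of $W_0$, with co-orientations preserved. The lift divides the horizontal boundary of $V$ into a top $t(V)$ and a bottom $b(V)$. These are disjoint subsurfaces of $\Sigma$. Exchanging either for the other preserves $[\widetilde\Sigma]$, so tautness gives $\chi(t(V))=\chi(b(V))=\chi(V)$.

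Say $V$ is black. The **slide** $\Sigma'$ of $\Sigma$ is obtained by making $V$ white, except for a thin collar of $b(V)$. Thus $t(V)$ is replaced by a copy of $b(V)$ and the vertical annuli.

Let $E\subset\Sigma$ be the horizontal boundary of the white part of the $I$-bundle of $\Sigma$. Let $\iota$ be the involution of $E$ exchanging the ends of fibres.

**Lemma 11.** *If $\Sigma$ is adapted, so is $\Sigma'$. Moreover, $t(V)$ can be isotoped into $E$, and in any such position it has no essential intersection with $\iota t(V)$.*

*Proof.* Push $\Sigma'$ off $\Sigma$ to the black side, and put $\Sigma^*=\Sigma\sqcup\Sigma'$. The region between the two surfaces is $V\cup(\Sigma\setminus t(V))\times I$. So the complement of $\Sigma^*$ is again the union of $W_0$ and an $I$-bundle. By Lemmas 3 and 7, $\Sigma'$ is an essential separating vertex surface with the lifting property.

Isotope $\Sigma$ in $Y\backslash\!\backslash\Sigma'$ to meet $J(\Sigma')$ horizontally. By (A), we may assume that $J(\Sigma^*)$ contains $J(\Sigma')\backslash\!\backslash\Sigma$ as a sub-bundle. Then
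$$W_0\subset W(\Sigma^*)\subset W(\Sigma').$$
By Lemma 3, each component of $W(\Sigma^*)$ contains a component of $W_0$.

A component of $W(\Sigma')$ containing no component of $W_0$ would therefore be cut by $\Sigma$ into sub-bundles of $J(\Sigma^*)$. Their fibres join into compact intervals, since every fibre between $\Sigma$ and $\Sigma'$ has an end on $\Sigma'$. The component would be an $I$-bundle in $Y$, contrary to the definition of $J(\Sigma')$.

So every component of $W(\Sigma')$ contains a component of $W_0$. None is an $I$-bundle in $M$. Otherwise $\Sigma$ would meet it horizontally, because fibres of $J(\Sigma^*)$ are essential. It would be cut into $I$-bundles, which contain no reduced piece. Hence $\Sigma'\in\mathcal S$.

By minimality, each component of $\widetilde W(\Sigma')$ contains exactly one component of $\widetilde W_0$. So the component $V'\supset V$ of $W(\Sigma')$ lifts to $\widetilde X$ and contains no other component of $W_0$.

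The part of $V'$ on the white side of $\Sigma$ is then a product sub-bundle with $t(V)$ in its bottom. Thus $t(V)\subset E$ is disjoint from $\iota t(V)$. The union of $V$ with the fibres over $t(V)$ is a copy of $V$, which shows that $\Sigma'$ is adapted.

Any other position of $t(V)$ in $E$ is isotopic to this one within $E$, unless an annulus of $t(V)$ is parallel in $\Sigma$ to a curve on a white component of $W_0$. The annulus between them would miss $J(\Sigma')\cap\Sigma$, whose annular components all meet $\partial\Sigma$. It would then join that white component to $V'$, which is impossible. ∎

We can therefore slide $V$ indefinitely, through adapted surfaces of constant Euler characteristic.

*Proof of Proposition 10 when $w$ is trivial.* Take components $G_1\subset V$ and $G_2\not\subset V$ of $G$, joined by a fixed path. Each group $\pi_1G_i$ contains a loxodromic element. This is clear unless $G_i$ is a solid torus. In that case its core fixes a vertex but no edge of the tree dual to $F$, whereas a parabolic that fixes a vertex also fixes an edge.

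Each slide changes the algebraic intersection number with the path by one, always in the same direction. So $\pi_1G_1$ and $\pi_1G_2$ fix vertices of the successive dual trees at distances tending to infinity. But by (C) only finitely many trees occur, and in each the two fixed sets are bounded. This is a contradiction. ∎

*Proof of Proposition 10 when $w$ is non-trivial.* We keep track of the trail left by $V$.

For subsurfaces $A_1,A_2$, let $A_1\vee A_2$ be their union in minimal position, with complementary disks added. A curve that has no essential intersection with either has none with $A_1\vee A_2$. A *column* is a product sub-bundle of the $I$-bundle, possibly disconnected, with a chosen lift to $\widetilde X$. It has a top and a bottom.

At each stage call the side containing $V$ black. We construct a white column $P$, and a union $U$ of $V$ with a black column, compatibly lifted, such that:

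- **(a)** $t(P)\subset b(U)$;
- **(b)** $t(U)$ is isotopic into $b(P)\vee t(V)$, and the components of $t(U)$ that miss $t(V)$ lie in $b(P)$.

Start with $U=V$ and $P=\emptyset$.

**The inductive step.** We are free to isotope the black side along $\Sigma$. Keep $t(P)$ fixed, together with the components of $t(U)$ that miss $t(V)$. By (b) and Lemma 11, the other components of $t(U)$ can be isotoped into $E$.

The subsurface $\iota b(P)=t(P)$ is disjoint from $b(P)$, and from $t(V)$ by (a). Together with Lemma 11, this shows that $b(P)\vee t(V)$ has no essential intersection with its image under $\iota$.

So we can arrange that the moving components meet $b(P)$ minimally, and that
$$\Psi=t(U)\cup b(P)\cup(\text{complementary disks})$$
is disjoint from $\iota\Psi$. For example, use geodesic representatives in an $\iota$-invariant non-positively curved metric in which $\partial b(P)$ and the fixed boundary curves are geodesic, and then separate parallel curves.

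Let $C\supset P$ be the column with bottom $\Psi$. Now slide $V$. Put $U'=V\cup C$, and let $P'$ be $U$ with $V$ replaced by the collar of $b(V)$. Then
$$t(P')=(t(U)\setminus t(V))\cup b(V)\ \subset\ (\Psi\setminus t(V))\cup b(V)=b(U'),$$
where $b(V)$ denotes the inserted copy. This is (a).

The new top of $V$ is $\iota t(V)$. The subsurface $t(U')=\iota\Psi$ is filled by $\iota t(V)$ and $t(P)$, and $t(P)\subset b(U)=b(P')$. The components of $\iota\Psi$ that miss $\iota t(V)$ are components of $t(P)$. This is (b).

Let $\chi_k=\chi(U)$ at stage $k$. Then $\chi(P)=\chi_{k-1}$ for $k\geq1$, and
$$\chi(\Sigma_0)\le\chi_{k+1}=\chi(\Psi)\le\chi_k\le0 .$$
So $\chi_k$ is eventually constant.

**Case 1: the limit is negative.** At a late stage, glue $U$ to $C$ along $t(U)$ and $t(P)$, and push them slightly off $\Sigma$ elsewhere. The resulting submanifold $Q\subset X$ has $\chi(Q)=\chi(C)-\chi(P)=0$. Each boundary component contains an essential curve, so $\partial Q$ consists of tori in $Y$.

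Tops have been glued only to bottoms, so $Q$ lifts to $\widetilde X$. Some component of $Q$ has non-abelian image in $\pi_1X$, since $\chi(t(U))<0$. This component has two disjoint lifts to the connected manifold $\widetilde X$. By Lemma 5, every complementary component of the first lift has abelian image in $\pi_1\widetilde X$. But one of them contains the second lift, a contradiction.

**Case 2: $\chi_k=0$ for all $k$.** Then $V$ is a solid torus in $M$, and all the subsurfaces above are unions of annuli. At each step we may place $t(V)$ disjointly from $b(P)$. Each slide then adds one column below each bottom annulus of $V$, and leaves the earlier columns in place.

After $2L$ slides, each bottom annulus continues downward through $2L$ disjoint columns. Slide $V$ back $L$ times along these columns. Now every horizontal annulus of $V$ continues through $L$ columns, and the surface is still essential by Lemma 3.

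Let $c\in\pi_1M$ be represented by these annuli. Since $V$ has at least three prongs, $c$ fixes three segments of length $L$ that leave a vertex of the dual tree by distinct edges.

Along each segment, $c$ is represented by disjoint simple curves on a surface of fixed Euler characteristic. For large $L$, two of these curves are isotopic, with the same orientation and the same direction of crossing. So some element commuting with $c$ translates one edge of the segment to a later one. Its attracting end lies in the branch containing that segment.

This gives three distinct attracting ends. But the centralizer of $c$ is abelian, so all its elements that act hyperbolically on the tree share one axis. This is a contradiction. ∎

## 6. Proof of Theorem 1

Let $Z$ be the closure of $\widehat X\setminus W_0$, and use coefficients $\mathbb Q^w$ throughout.

By Proposition 10, $H^0(\widehat X)\to H^0(W_0)$ is onto. By Lemma 8, $H^1(\widehat X)\to H^1(W_0)$ is injective. Hence $H^1(\widehat X,W_0)=0$, and Lefschetz duality gives $H_2(Z)=0$.

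Let $Z_i$ be a component of $Z$, and let $H_i\le\mathbb F$ be the image of its fundamental group. Since $\pi_1Z_i\to H_i$ is onto and $w$ factors through it,
$$-\chi(Z_i)=b_1(Z_i)-b_0(Z_i)\ \ge\ b_1(H_i)-b_0(H_i)=\operatorname{rank}H_i-1 .$$
Also $-\chi(Z_i)\ge0$, because $\partial Z_i$ contains no spheres.

The manifolds $Z$ and $W_0$ have the same boundary, and $Z$ contains $\Sigma_0$. So Lemma 6 gives
$$-\chi(W_0)=-\chi(Z)\ \ge\ \sum_i\max(\operatorname{rank}H_i-1,0)\ \ge\ n-1 .$$
Since $\Sigma_0$ is faithful, Lemma 3 shows that it is essential in $M$ and that $\chi(\operatorname{guts}(M\backslash\!\backslash\Sigma_0))=\chi(W_0)$. The volume bound follows from (B). ∎

Corollary 2 follows by applying the theorem to the all-$A$ and all-$B$ states, which are homogeneous. The inequality is trivial when $n\le1$.
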